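\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\fk}{\mathfrak k}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dd}{\mathrm d}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\title[Genericity of the Hawking--Penrose condition]{Genericity of the Hawking--Penrose condition\\ and singularities of closed vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{83C75, 83C05, 53C50, 57N75}

\begin{document}

\begin{abstract}
We consider the solutions of the vacuum constraint equations on a closed manifold of dimension $n\ge3$, with arbitrary cosmological constant and arbitrary mean curvature. We prove that, for an open and dense set of them, the maximal development satisfies the generic condition of Hawking and Penrose. When the cosmological constant vanishes these developments are timelike geodesically incomplete, so that Bartnik's splitting conjecture holds for an open and dense set of vacuum data. We also prove that data without Killing fields are open and dense, removing the mean curvature hypothesis from a theorem of Beig, Chru\'sciel and Schoen. The proofs follow the transversality scheme of Biliotti, Javaloyes and Piccione, with high frequency gravitational waves in place of compactly supported perturbations.
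\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Genericity assumptions have been part of the theory of spacetime singularities since its early days. By a theorem of Hawking and Penrose \cite{HP}, a spacetime with a compact Cauchy hypersurface and with $\Ric(v,v)\ge0$ for all timelike $v$ has an incomplete causal geodesic, provided that it satisfies the \emph{generic condition}: on each inextendible causal geodesic, with tangent $v$, there is a point where
\[v_{[a}R_{b]cd[e}v_{f]}v^cv^d\ne0.\]
The static product over a flat torus shows that some such hypothesis is needed. Its name records the expectation that only exceptional solutions of the field equations violate it. Lerner \cite{Ler} studied the genericity of the condition among Lorentzian metrics subject to an energy inequality, and Beem and Harris \cite{BH} studied it as an algebraic condition on the curvature at one point. These results say nothing about vacuum spacetimes, since an arbitrary perturbation of the metric destroys the field equations. As far as we know, the generic condition has not been shown to be generic among solutions of the vacuum equations. Our aim is to prove this for spatially closed spacetimes.

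Two other problems are closely related. The first is Bartnik's conjecture \cite{Bar}: a spacetime with a compact Cauchy hypersurface and $\Ric(v,v)\ge0$ for timelike $v$ is either timelike geodesically incomplete or a static product. It is known in the presence of a Cauchy hypersurface of constant mean curvature (CMC), and under various conditions on the causal structure or on the curvature \cite{Bar,EG,GV,GL}. The second is whether generic vacuum spacetimes have no symmetries. For $n=3$, Beig, Chru\'sciel and Schoen \cite{BCS} proved this on closed manifolds for data whose mean curvature is close to a constant, and in two noncompact settings. They also showed that the absence of global symmetries generically implies the absence of local ones. The general closed case was left open. In both problems the mean curvature hypothesis is a real restriction, because there are closed vacuum spacetimes with no CMC Cauchy hypersurface \cite{CIP,LO}.

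Let $\Sigma$ be a closed connected manifold of dimension $n\ge3$, let $\Lambda\in\R$, and let $\cV$ be the space of \emph{all} smooth vacuum initial data on $\Sigma$ with cosmological constant $\Lambda$, with the $C^\infty$ topology. We prove that:
\begin{itemize}
\item there is an open and dense subset of $\cV$ whose maximal developments satisfy the generic condition (Theorem~\ref{thm:generic});
\item if $\Lambda=0$, all these developments are \emph{timelike} geodesically incomplete (Corollary~\ref{cor:incomplete});
\item the data whose development has no nontrivial Killing field form an open and dense subset of $\cV$ (Theorem~\ref{thm:nokids}), and generic data have no local Killing field at any point of $\Sigma$ (Proposition~\ref{prop:local}).
\end{itemize}
Thus Bartnik's conjecture holds in vacuum outside a closed nowhere dense set of data. We do not prove it for the remaining data.

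The method comes from the work of Biliotti, Javaloyes and Piccione \cite{BJP} on semi-Riemannian geodesics, which in turn follows White \cite{Whi}. One forms the set of pairs consisting of a metric and an object attached to it, shows that this set is cut out transversally, and applies Sard's theorem to its projection onto the space of metrics. In \cite{BJP}, transversality is checked by means of a tensor supported near a short arc of a geodesic, with prescribed derivative along the arc. Here the object is a direction along which the tidal forces vanish to high order.

Three obstacles have to be overcome. First, our perturbations must solve the linearized constraints, so they cannot be prescribed freely. We use short gravitational waves, whose leading term can be prescribed. Second, the space $\cV$ need not be a manifold at data with symmetries, where a linearized solution is tangent to true solutions only if certain quadratic charges vanish \cite{BD,Mon2}. The structure of these singular points is known for CMC data \cite{AMM}. For general data, we show that the charges of a few waves can be balanced against each other, unless some Killing field is everywhere causal. In that case we show that the data lie in a static product, and the waves can be balanced against a homogeneous expansion, as in the example of Brill and Deser \cite{BD}. Third, the theorem of Hawking and Penrose gives only causal incompleteness, while Bartnik's conjecture concerns timelike geodesics. A Riccati estimate which is uniform as timelike geodesics become null closes this gap.

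The material is arranged as follows. Section~\ref{sec:prelim} sets up the constraint map and a right inverse for its linearization. Section~\ref{sec:abstract} contains a finite dimensional reduction of the constraints and the transversality argument, Proposition~\ref{prop:sard}. In Section~\ref{sec:waves} we construct the waves and compute their charges and their curvature. The results listed above are proved in Section~\ref{sec:main}, and Section~\ref{sec:final} collects some consequences and questions.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Geometric preliminaries}
We fix $\Sigma$, $n\ge3$ and $\Lambda$ as above. Tensors are smooth unless otherwise stated. Let $\cD$ be the set of pairs $u=(g,K)$, where $g$ is a Riemannian metric and $K$ is a symmetric $2$-tensor on $\Sigma$. A \emph{variation} is a pair $h=(\gamma,\kappa)$ of symmetric $2$-tensors. Put $E=\R\oplus T\Sigma$. The \emph{constraint map}
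\[\Phi(u)=\big(R_g-|K|^2+(\tr K)^2-2\Lambda,\ 2(\dv K-\dd\tr K)\big)\]
takes values in the sections of $E^*$, and $\cV=\Phi^{-1}(0)$. The space $\cV$ is completely metrizable. A subset is \emph{generic} if it contains a countable intersection of dense open sets.

Suppose that $u$ is induced on a spacelike hypersurface of a spacetime $(M,\bar g)$, with future unit normal $\nu$ and $K=\bar g(\overline\nabla\nu,\cdot)$. We identify $E$ with $TM\vert_\Sigma$ by $(N,X)\mapsto N\nu+X$. If $G$ is the Einstein tensor, the Gauss and Codazzi equations read
\begin{equation}\label{eq:GC}
\langle\xi,\Phi(u)\rangle=2(G+\Lambda\bar g)(\nu,\xi),\qquad\xi\in E.
\end{equation}
Each $u\in\cV$ has a maximal globally hyperbolic development $(M,\bar g)$, which solves $G+\Lambda\bar g=0$ and has $\Sigma$ as a Cauchy hypersurface \cite{CBG}. We call it simply the \emph{development} of $u$.

For $u\in\cV$ we write $L=D\Phi(u)$, and we let $\fk$ be the kernel of the formal adjoint $L^*$, a space of sections of $E$. Its elements are called \emph{Killing initial data} (KIDs). Restriction to $\Sigma$ is an isomorphism from the space of Killing fields of the development onto $\fk$, see \cite{Mon1,BC}. We put
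\[\cV_0=\{u\in\cV:\fk=\{0\}\}.\]
For a Killing field $\xi$, the tensor $\overline\nabla\xi$ is antisymmetric, and so it is determined at $x\in\Sigma$ by the derivatives of $\xi$ along $T_x\Sigma$. Consequently:
\begin{itemize}
\item[(K)] a Killing field on a connected open subset of $M$ vanishes identically if its restriction to $\Sigma$ has vanishing $1$-jet at one point.
\end{itemize}

We set $\Rm(a,b,c,d)=\bar g(R(a,b)c,d)$, where $R(a,b)=[\overline\nabla_a,\overline\nabla_b]-\overline\nabla_{[a,b]}$. In this notation, an inextendible causal geodesic $\beta$ violates the generic condition if and only if
\begin{equation}\label{eq:nongeneric}
\Rm(w,\beta',\beta',w)\equiv0\quad\text{for every parallel field $w\perp\beta'$ along $\beta$},
\end{equation}
see \cite[Chapter~2]{BEE}.

Near $\Sigma$ the development has the Gaussian form $\bar g=-\dd t^2+g_t$, where
\begin{equation}\label{eq:evol}
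\partial_tg=2K,\qquad\partial_tK=-\Ric_g+2K\circ K-(\tr K)K+\tfrac{2\Lambda}{n-1}\,g.
\end{equation}
For any $u\in\cD$, these equations determine $g_t$ as a formal power series in $t$. Let $T_j(u)$ be the value at $t=0$ of $\overline\nabla^j\Rm$ for the formal metric $-\dd t^2+g_t$. It is a section of $(E^*)^{\otimes(j+4)}$, whose value at $x$ is a smooth function of a finite jet of $u$ at $x$. If $u\in\cV$, it is the restriction to $\Sigma$ of the tensor $\overline\nabla^j\Rm$ of the development.

\subsection{Functional analytic preliminaries}
Fix $u\in\cV$. Integrals are taken with respect to the volume of $g$, and the H\"older exponent is always $\alpha=\frac12$. We have
\begin{equation}\label{eq:L}
L(\gamma,\kappa)=\big(\dv\dv\gamma-\Delta\tr\gamma,\ 2(\dv\kappa-\dd\tr\kappa)\big)+\ldots,
\end{equation}
where the omitted terms are of order at most one in $\gamma$ and of order zero in $\kappa$. Let $\fk^\perp$ be the annihilator of $\fk$ in the sections of $E^*$. For a section $\zeta=(f,Y)$ of $E$, put
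\[B\zeta=\big(fg,\ \mathcal L_Yg-\tfrac2{n-1}(\dv Y)g\big).\]
Variations of this kind are used by Corvino and Schoen \cite{CS}, and the next lemma is essentially well known.

\begin{lem}\label{lem:inverse}
The space $\fk$ is finite dimensional, and the image of $L$ is $\fk^\perp$. There are a finite dimensional space $W$ of smooth variations and a right inverse $S$ of $L$, defined on $\fk^\perp$, of the form $S\eta=B\zeta+w$ with $w\in W$. The map $\eta\mapsto(\zeta,w)$ is bounded from $C^{m,\alpha}$ to $C^{m+2,\alpha}\times W$ for all $m\ge0$, and from $L^2$ to $H^2\times W$.
\end{lem}
\begin{proof}
By \eqref{eq:L}, the second order operator $A=LB$ has principal part
\[(f,Y)\longmapsto\big(-(n-1)\Delta f,\ 2\dv\mathcal L_Yg\big),\]
and so it is elliptic. Its image is the annihilator of the finite dimensional space $\Ker A^*$. The image of $L$ contains that of $A$. Hence it is the annihilator of a subspace of $\Ker A^*$, which must be $\fk$. Choose $W$ so that $L$ maps it isomorphically onto a complement of the image of $A$ in $\fk^\perp$. By elliptic theory, $(\zeta,w)\mapsto A\zeta+Lw$ is an isomorphism from $(\Ker A)^\perp\times W$ onto $\fk^\perp$ in each of the stated norms. Its inverse defines $S$.
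\end{proof}

In particular $\cV_0$ is open in $\cV$. Indeed, if $u\in\cV_0$ then $LS$ is the identity of $C^{0,\alpha}$. So $D\Phi(u')S$ is invertible for $u'$ near $u$, and $D\Phi(u')^*$ has no kernel.

We define a symmetric bilinear map $Q$ on variations, with values in $\fk^*$, by
\[Q(h,h')(\xi)=\int_\Sigma\big\langle\xi,D^2\Phi(u)(h,h')\big\rangle.\]
For $h\in\Ker L$, the components of $Q(h,h)$ are the quadratic charges of \cite{Mon2}. Write $*$ for metric contractions with universal constant coefficients, and $b$ for smooth tensors that depend on $u$. Then
\begin{equation}\label{eq:D2}
\begin{split}
D^2\Phi(u)(h,h)={}&\gamma*\nabla^2\gamma+\nabla\gamma*\nabla\gamma+\kappa*\kappa+\gamma*\nabla\kappa+\nabla\gamma*\kappa\\
&+b*\gamma*\gamma+b*\gamma*\nabla\gamma+b*\gamma*\kappa.
\end{split}
\end{equation}
An integration by parts shows that $Q$ is bounded on $H^1\times L^2$.

\section{An abstract genericity result}\label{sec:abstract}

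We first reduce the constraints to finitely many equations. When $\fk=\{0\}$ this is the linearization stability theorem of Fischer and Marsden \cite{FM}.

\begin{lem}\label{lem:reduction}
Let $u\in\cV$, and let $Z\subset\Ker L$ be a finite dimensional space of smooth variations. There are a neighborhood $O$ of $0$ in $Z$, a smooth family $(u_z)_{z\in O}$ in $\cD$, and a smooth map $\Psi:O\to\fk^*$ such that:
\begin{itemize}
\item[(a)] $u_z=u+z+O(|z|^2)$ and $\Psi(z)=\frac12Q(z,z)+O(|z|^3)$;
\item[(b)] if $\Psi(z)=0$, then $u_z\in\cV$;
\item[(c)] if $\Psi(z)=0$ and $\dd\Psi(z)$ is surjective, then $u_z\in\cV_0$.
\end{itemize}
\end{lem}
\begin{proof}
Identify $E$ with $E^*$ by means of $g$, and let $\Pi$ be the $L^2$-orthogonal projection onto $\fk^\perp$. The map
\[Z\times(C^{0,\alpha}\cap\fk^\perp)\ni(z,\eta)\longmapsto\Pi\,\Phi(u+z+S\eta)\in C^{0,\alpha}\cap\fk^\perp\]
is smooth near the origin. Its differential there is $(z,\eta)\mapsto\eta$. By the implicit function theorem, its zero set is locally the graph of a smooth map $\eta(z)=O(|z|^2)$. Put $u_z=u+z+S\eta(z)$. We take $O$ so small that $\Pi\,D\Phi(u_z)S$ is invertible and $D\Phi(u_z)B$ is elliptic for all $z\in O$.

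Write $S\eta(z)=B\zeta+w$. Since $\Phi(u_z)\in\fk$ is smooth, $\zeta\in C^{2,\alpha}$ solves a nonlinear elliptic system with smooth coefficients, and so it is smooth. By elliptic regularity, $\Pi\,D\Phi(u_z)S$ is invertible on $C^{m,\alpha}\cap\fk^\perp$ for every $m$. The implicit function theorem in these spaces shows that $\eta$ is a smooth map from $O$ to every $C^{m,\alpha}$. Thus the family $u_z$ is smooth.

Define $\Psi(z)(\xi)=\int\langle\xi,\Phi(u_z)\rangle$ for $\xi\in\fk$. As $\xi$ annihilates the image of $L$, Taylor's formula gives (a). As $\Phi(u_z)\in\fk$, we have (b). If $\dd\Psi(z)$ is surjective, differentiation of $\Phi(u_z)$ in $z$ shows that the image of $D\Phi(u_z)$ contains $\fk$. This image is also mapped onto $\fk^\perp$ by $\Pi$. Hence $D\Phi(u_z)$ is surjective, which proves (c).
\end{proof}

The following use of a regular zero of a quadratic map is familiar in control theory, see \cite[Chapter~20]{AS}.

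\begin{cor}\label{cor:regzero}
Let $u$ and $Z$ be as above. If some $h\in Z$ satisfies $Q(h,h)=0$ and $Q(h,\cdot):Z\to\fk^*$ is surjective, then $u$ is in the closure of $\cV_0$.
\end{cor}
\begin{proof}
The map $(s,z)\mapsto s^{-2}\Psi(sz)$ extends smoothly to $s=0$, where it equals $\frac12Q(z,z)$. It vanishes at $(0,h)$, and its derivative in $z$ is surjective there. So for small $s$ it has a zero $z(s)\to h$ at which the derivative in $z$ is surjective. Then $u_{sz(s)}\in\cV_0$ for $s\ne0$, and $u_{sz(s)}\to u$.
\end{proof}

Now let $P$ be a finite dimensional manifold and $\pi:P\to\Sigma$ a smooth map. By a \emph{test} we mean a map $F=(F_0,\ldots,F_m):\cD\times P\to\R^{m+1}$ such that $F(u,\theta)$ is a smooth function of $\theta$ and of a finite jet of $u$ at $\pi(\theta)$.

\begin{prop}\label{prop:sard}
Let $F$ be a test with $m\ge\dim P$. Assume the following transversality condition:
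\begin{equation}\label{eq:transv}
D_uF(u,\theta):\Ker L\longrightarrow\R^{m+1}\ \text{ is surjective for all }u\in\cV_0,\ \theta\in P.
\end{equation}
Then, for every compact $C\subset P$, the set
\[\big\{u\in\cV:F(u,\theta)\ne0\text{ for all }\theta\in C\big\}\]
is open in $\cV$, and its closure contains $\cV_0$.
\end{prop}
\begin{proof}
Openness follows from the continuity of $F$ and the compactness of $C$. Let $u\in\cV_0$. For each $\theta\in C$, some finite dimensional subspace of $\Ker L$ is mapped onto $\R^{m+1}$ by $D_uF(u,\theta)$, and the same subspace works for nearby $\theta$. By compactness, one finite dimensional $Z\subset\Ker L$ works for all $\theta\in C$.

Since $\fk=\{0\}$, the family $u_z$ of Lemma~\ref{lem:reduction} lies in $\cV$. The map $(z,\theta)\mapsto F(u_z,\theta)$ is a submersion on the product of a neighborhood of $0$ and a neighborhood of $C$. Its zero set there is either empty or a manifold of dimension
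\[\dim Z+\dim P-m-1<\dim Z.\]
By Sard's theorem, its projection to $Z$ has measure zero. So there are arbitrarily small $z$ for which $F(u_z,\cdot)$ has no zero in $C$.
\end{proof}

\section{High frequency solutions of the linearized constraints}\label{sec:waves}

\subsection{Construction}
Fix $u\in\cV$. A \emph{profile} is a pair $(\varphi,\sigma)$, where $\varphi$ is a function and $\sigma$ is a symmetric $2$-tensor on $\Sigma$, such that
\[\dd\varphi\ne0\ \text{ on }\operatorname{supp}\sigma,\qquad\tr\sigma=0,\qquad\sigma(\nabla\varphi,\cdot)=0.\]
We write $\omega=\nabla\varphi/|\dd\varphi|$ on the support of $\sigma$. There are profiles supported in any neighborhood of a point $x$, with $\nabla\varphi(x)$ any given unit vector and $\sigma(x)$ any given trace free form on its orthogonal complement. Nonzero forms of this kind exist because $n\ge3$. For $\lambda\ge1$ consider the complex variations
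\[\tilde h_\lambda=e^{i\lambda\varphi}\big(\lambda^{-1}\sigma,\ \tfrac i2|\dd\varphi|\,\sigma\big),\qquad h_\lambda=\tilde h_\lambda-SL\tilde h_\lambda.\]
The first is the Cauchy datum of a wave of geometric optics, as in \cite{Isa,CB}. The real and imaginary parts of the second are smooth and lie in $\Ker L$.

\begin{lem}\label{lem:remainder}
Write $h_\lambda-\tilde h_\lambda=(r_\lambda,r'_\lambda)$. As $\lambda\to\infty$:
\begin{itemize}
\item[(a)] $\Vert r_\lambda\Vert_{C^m}+\Vert r_\lambda'\Vert_{C^{m-1}}=O(\lambda^{m-3/2})$ for every $m\ge2$;
\item[(b)] $(r_\lambda,r_\lambda')\to0$ strongly, and $h_\lambda\to0$ weakly, in $H^1\times L^2$.
\end{itemize}
\end{lem}
\begin{proof}
In \eqref{eq:L}, the terms of order $\lambda$ vanish by the definition of a profile. Hence
\[L\tilde h_\lambda=e^{i\lambda\varphi}(b_0+\lambda^{-1}b_1),\]
with $b_0,b_1$ smooth and supported in $\operatorname{supp}\sigma$. Its norm in $C^{m-2,\alpha}$ is $O(\lambda^{m-3/2})$, so (a) follows from Lemma~\ref{lem:inverse}. By the Riemann--Lebesgue lemma it tends weakly to $0$ in $L^2$. Therefore $(r_\lambda,r_\lambda')$ tends to $0$ weakly in $H^2\times H^1$, and strongly in $H^1\times L^2$. Finally, $\tilde h_\lambda$ tends weakly to $0$ in $H^1\times L^2$.
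\end{proof}

\subsection{The charges of a wave}

\begin{lem}\label{lem:charge}
Let $p_\lambda=\operatorname{Re}h_\lambda$. For every $\xi=(N,X)\in\fk$,
\[\lim_{\lambda\to\infty}Q(p_\lambda,p_\lambda)(\xi)=-\tfrac12\int_\Sigma|\dd\varphi|^2|\sigma|^2\big(N+g(X,\omega)\big).\]
Moreover, $Q(h,p_\lambda)\to0$ for every fixed variation $h$. If $\hat p_\lambda$ comes from a second profile whose support is disjoint from that of $\sigma$, then $Q(p_\lambda,\hat p_\lambda)\to0$.
\end{lem}
\begin{proof}
Since $Q$ is bounded on $H^1\times L^2$, Lemma~\ref{lem:remainder}(b) gives the last two statements. It also allows us to replace $p_\lambda$ by
\[\gamma=\lambda^{-1}\cos(\lambda\varphi)\,\sigma,\qquad\kappa=-\tfrac12|\dd\varphi|\sin(\lambda\varphi)\,\sigma.\]
For this variation the second line of \eqref{eq:D2} is $O(\lambda^{-1})$. At each point, the first line agrees up to $O(\lambda^{-1})$ with its value on a Euclidean background, with $\sigma$ constant and $\varphi$ affine.

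We compute this value in Euclidean coordinates $(x,y^A)$ with $\omega=\partial_x$, denoting $\partial_x$ by a prime. The metric $\dd x^2+a_{AB}(x)\,\dd y^A\dd y^B$ has scalar curvature
\[-\tr(a^{-1}a'')+\tfrac34\tr\big((a^{-1}a')^2\big)-\tfrac14\big(\tr(a^{-1}a')\big)^2.\]
If $K=K_{AB}(x)\,\dd y^A\dd y^B$, then $\dv K=-\frac12\tr(a^{-1}a'a^{-1}K)\,\dd x$. Put $a=I+s\gamma$ and $K=s\kappa$, and recall that $\gamma$ and $\kappa$ are trace free. The coefficient of $s^2$ in $\Phi$ is
\[\Big(\langle\gamma,\gamma''\rangle+\tfrac34|\gamma'|^2-|\kappa|^2,\ \big(2\langle\gamma,\kappa\rangle'-\langle\gamma',\kappa\rangle\big)\,\dd x\Big).\]
Let $\rho=|\dd\varphi|^2|\sigma|^2$. Over one period, the first component has mean $(-\frac12+\frac38-\frac18)\rho=-\frac14\rho$, and the second has mean $-\frac14\rho\,\dd x$. The second derivative $D^2\Phi$ is twice this coefficient. Its oscillating part contributes $o(1)$ to the integral, by the Riemann--Lebesgue lemma.
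\end{proof}

\subsection{The curvature of a wave}

\begin{lem}\label{lem:curv}
Let $x\in\Sigma$, and assume that $\omega=\nabla\varphi(x)$ is a unit vector. Define $k\in E_x^*$ by $k(N,X)=N+g(\omega,X)$, and extend $\sigma$ to $E$ by zero on $\nu$. For $v_1,\ldots,v_j,v,w\in E_x$, put $y=k(v)w-k(w)v$. Then
\begin{multline*}
\big(DT_j(u)h_\lambda\big)(v_1,\ldots,v_j;w,v,v,w)\\
=-\tfrac12\,i^{j+2}\lambda^{j+1}e^{i\lambda\varphi(x)}\,k(v_1)\cdots k(v_j)\,\sigma(y,y)+O(\lambda^{j+1/2}).
\end{multline*}
\end{lem}
\begin{proof}
Let $\gamma_t$ be the variation of the formal series $g_t$ induced by $h_\lambda$. Then $(\gamma_0,\frac12\partial_t\gamma_t\vert_{t=0})=h_\lambda$. Linearizing \eqref{eq:evol}, we get
\begin{equation}\label{eq:linevol}
\partial_t^2\gamma_{ab}=\Delta\gamma_{ab}+\nabla_a\nabla_b\tr\gamma-\nabla_a(\dv\gamma)_b-\nabla_b(\dv\gamma)_a+\ldots,
\end{equation}
where the omitted terms have order at most one in $(t,x)$, with coefficients independent of $\lambda$.

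Use normal coordinates at $x$. We claim that, for every derivative of total order $m=l+|\mu|\ge2$,
\begin{equation}\label{eq:jets}
\partial_t^l\partial_x^\mu\gamma\,\big\vert_{(0,x)}=i^m\lambda^{m-1}e^{i\lambda\varphi(x)}\,\omega^\mu\,\sigma(x)+O(\lambda^{m-3/2}).
\end{equation}
For $l\le1$ this is Lemma~\ref{lem:remainder}(a), which also shows that derivatives of total order at most one are $O(\lambda^{1/2})$. For $l\ge2$, we argue by induction on $l$, applying $\partial_t^{l-2}\partial_x^\mu$ to \eqref{eq:linevol}. All resulting terms on the right have fewer than $l$ time derivatives. Those of total order less than $m$ are $O(\lambda^{m-3/2})$. Among those of order $m$, the Laplacian gives the leading term of \eqref{eq:jets}. The others have zero leading term, since $\tr\sigma=0$ and $\sigma(\omega,\cdot)=0$. This proves the claim.

The linearization of $\overline\nabla^j\Rm(v_1,\ldots,v_j;w,v,v,w)$ is an operator of order $j+2$ in $\gamma$, with principal part
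\[-\tfrac12\,\partial_{v_1}\cdots\partial_{v_j}\big[\partial_v^2\gamma(w,w)+\partial_w^2\gamma(v,v)-2\partial_v\partial_w\gamma(v,w)\big].\]
By \eqref{eq:jets}, to leading order each derivative in a direction $v'$ acts as multiplication by $i\lambda k(v')$. The formula follows.
\end{proof}

\begin{lem}\label{lem:choice}
Let $v,w\in E_x$ be linearly independent, and let $\xi\in E_x$ be nonzero. There is a profile as in Lemma~\ref{lem:curv} with $k(v)\ne0$, $k(\xi)\ne0$ and $\sigma(y,y)\ne0$.
\end{lem}
\begin{proof}
Each of the equations $k(v)=0$ and $k(\xi)=0$ defines a nowhere dense set of unit vectors $\omega$. The plane spanned by $v$ and $w$ contains the null vector $\nu-\omega$ for at most two values of $\omega$. Choose $\omega$ outside these sets. Then $y$ is a nonzero vector of the plane, so it is not a multiple of $\nu-\omega$. Since $k(y)=0$, it follows that $y$ has nonzero projection onto $\omega^\perp\subset T_x\Sigma$. As $\dim\omega^\perp\ge2$, some trace free form on $\omega^\perp$ does not vanish on this projection.
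\end{proof}

\section{Generic vacuum spacetimes}\label{sec:main}

\subsection{Data with a causal Killing field}
By Lemma~\ref{lem:charge}, all waves have charges of the same sign with respect to an element of the cone
\[\fk^+=\big\{(N,X)\in\fk:N\ge|X|\text{ on }\Sigma\big\}.\]
We need a linearized solution whose charges have the opposite sign. We will use Galloway's version \cite{Gal} of the Lorentzian splitting theorem: \emph{a connected globally hyperbolic spacetime with $\Ric(v,v)\ge0$ for all timelike $v$, containing a complete timelike line, is isometric to a product $(\R\times\Sigma_0,-\dd s^2+g_0)$}. A line is an inextendible causal geodesic that realizes the Lorentzian distance between any two of its points. We find one by Mather's method of invariant measures \cite{Mat}; compare \cite{Suh}.

\begin{lem}\label{lem:split}
Suppose that $u\in\cV$ has a KID $(N,X)$ with $N>0$ everywhere. Then $\Lambda=0$, and $u$ is induced on a spacelike hypersurface of a product $(\R\times\Sigma_0,-\dd s^2+g_0)$ with $g_0$ Ricci flat.
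\end{lem}
\begin{proof}
Let $\xi$ be the corresponding Killing field. The $1$-form $\Ric(\xi,\cdot)$ is the divergence of the $2$-form $\overline\nabla\xi$. By Stokes' theorem,
\[0=\int_\Sigma\Ric(\xi,\nu)=-\tfrac{2\Lambda}{n-1}\int_\Sigma N,\]
and so $\Lambda=0$. The flow of $\xi$ gives coordinates near $\Sigma$ in which $\xi=\partial_t$ and
\[\bar g=-N^2\dd t^2+g_{ab}(\dd x^a+X^a\dd t)(\dd x^b+X^b\dd t).\]
The coefficients do not depend on $t$, so this formula defines a Ricci flat metric on all of $\widehat M=\R\times\Sigma$. Causal curves parameterized by $t$ have bounded speed in $\Sigma$. Thus the levels of $t$ are Cauchy hypersurfaces, and $\widehat M$ is globally hyperbolic. It suffices to find a complete timelike line in $\widehat M$.

Let $\mathcal C$ be the set of causal vectors $v$ with $\dd t(v)=1$, modulo translations in $t$. It is compact, and geodesics parameterized by $t$ define a continuous flow on it. The function $\ell(v)=|\bar g(v,v)|^{1/2}$ is continuous on $\mathcal C$. Put $c=\min N>0$. A curve orthogonal to the levels of $t$, running from $t=0$ to $t=T$, has length at least $cT$. Join its endpoints by a maximal geodesic $\beta_T$. Let $\mu_T$ be the image of the normalized Lebesgue measure of $[0,T]$ under $t\mapsto\beta_T'(t)\in\mathcal C$. Along some sequence $T\to\infty$, the measures $\mu_T$ converge weakly to a probability measure $\mu$. This measure is invariant under the flow, and $\int\ell\,\dd\mu\ge c$.

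Let $v\in\operatorname{supp}\mu$ and $R>0$. Parameters within $R$ of the ends of $[0,T]$ carry mass at most $2R/T$. Hence $v$ is a limit in $\mathcal C$ of vectors $\beta_T'(t)$ with $R\le t\le T-R$. Since the Lorentzian distance is continuous, the geodesic of $v$ is maximal on $[-R,R]$. As $R$ is arbitrary, it is a line.

The set $\{\ell>c/2\}$ has positive measure. By Poincar\'e's recurrence theorem, it contains some $v\in\operatorname{supp}\mu$ whose orbit returns to it at infinitely many positive and infinitely many negative integer times. By uniform continuity, each return contributes a definite amount of length. So the line of $v$ is timelike and has infinite length in both directions, that is, it is complete.
\end{proof}

\begin{prop}\label{prop:expansion}
For every $u\in\cV$ there is $h_0\in\Ker L$ such that $Q(h_0,h_0)(\xi)>0$ for all $\xi\in\fk^+\setminus\{0\}$.
\end{prop}
\begin{proof}
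If $\fk^+=\{0\}$, take $h_0=0$. Otherwise, let $(N,X)\in\fk^+$ be nonzero. At a zero of $N$, the inequalities $0\le|X|\le N$ would force the $1$-jet of $(N,X)$ to vanish, contrary to (K). So $N>0$, and Lemma~\ref{lem:split} applies.

Near the compact hypersurface $\Sigma\subset\R\times\Sigma_0$, consider for small $\varepsilon$ the metrics
\[\bar g_\varepsilon=-\dd s^2+(1+\varepsilon s)^2g_0.\]
Since $g_0$ is Ricci flat, the Friedmann formulas give their Einstein tensors:
\[G_\varepsilon=\varepsilon^2G_2+O(\varepsilon^3),\qquad G_2=\tfrac{n-1}2\big(n\,\dd s^2-(n-2)g_0\big).\]
If $\xi$ is a nonzero future causal vector, then $|g_0(\nu,\xi)|\le\dd s(\nu)\,\dd s(\xi)$, and so
\[G_2(\nu,\xi)\ge(n-1)\,\dd s(\nu)\,\dd s(\xi)>0.\]
Let $u_\varepsilon$ be the data induced on $\Sigma$ by $\bar g_\varepsilon$, and let $h_0$ be their derivative at $\varepsilon=0$. By \eqref{eq:GC},
\[\langle\xi,\Phi(u_\varepsilon)\rangle=2\varepsilon^2G_2(\nu,\xi)+O(\varepsilon^3)\]
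for every section $\xi$ of $E$. Differentiating once gives $Lh_0=0$. Now take $\xi\in\fk^+\setminus\{0\}$, integrate, and differentiate twice. Since $\xi$ annihilates the image of $L$, we obtain $Q(h_0,h_0)(\xi)=4\int G_2(\nu,\xi)>0$.
\end{proof}

\subsection{Genericity of data without symmetries}

\begin{teo}\label{thm:nokids}
The set $\cV_0$ of data without KIDs is open and dense in $\cV$.
\end{teo}
\begin{proof}
Openness was noted after Lemma~\ref{lem:inverse}. Let $u\in\cV$ have $\fk\ne\{0\}$. For $x\in\Sigma$ and a unit vector $\omega\in T_x\Sigma$, define $e_{x,\omega}\in\fk^*$ by
\[e_{x,\omega}(N,X)=N(x)+g(X(x),\omega).\]
Let $\mathcal K\subset\fk^*$ be the convex cone generated by these functionals. Its dual cone is $\fk^+$. Take $h_0$ from Proposition~\ref{prop:expansion}, and put $q=Q(h_0,h_0)$. Then $q$ is an interior point of $\mathcal K$. Otherwise, separation would give a nonzero $\xi\in\fk^+$ with $q(\xi)\le0$.

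In particular, finitely many $e_{x,\omega}$ span $\fk^*$. Subtracting a small multiple of their sum from $q$, we remain in $\mathcal K$. Hence
\begin{equation}\label{eq:balance}
q=\sum_{l=1}^ma_l\,e_l,\qquad a_l>0,\qquad e_1,\ldots,e_m\ \text{ span }\fk^*,
\end{equation}
with $e_l=e_{x_l,\omega_l}$. The existence of a representation \eqref{eq:balance} is stable under small changes of the $e_l$. We may therefore assume first that the points $x_l$ are distinct. We may then replace $e_l$ by the average
\[e_l(N,X)=\tfrac12\int_\Sigma|\dd\varphi_l|^2|\sigma_l|^2\Big(N+g\Big(X,\frac{\nabla\varphi_l}{|\dd\varphi_l|}\Big)\Big).\]
Here the profiles $(\varphi_l,\sigma_l)$ have small disjoint supports around the points $x_l$, and they satisfy $\nabla\varphi_l(x_l)=\omega_l$ and $\frac12\int|\dd\varphi_l|^2|\sigma_l|^2=1$.

Let $p^l_\lambda\in\Ker L$ be the corresponding real waves. For $c\in\R^m$ put
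\[h(c)=h_0+\sum_lc_l\,p^l_\lambda.\]
By Lemma~\ref{lem:charge}, as $\lambda\to\infty$ the polynomial maps $c\mapsto Q(h(c),h(c))$, of degree at most two, converge to
\[c\longmapsto q-\sum_lc_l^2\,e_l.\]
By \eqref{eq:balance}, the limit vanishes at $c_l=\sqrt{a_l}$, and its differential is surjective there. So for large $\lambda$ the map $c\mapsto Q(h(c),h(c))$ also has a zero with surjective differential. Corollary~\ref{cor:regzero} applies, with $Z$ the span of $h_0,p^1_\lambda,\ldots,p^m_\lambda$.
\end{proof}

\subsection{Genericity of the Hawking--Penrose condition}
Let $\mathcal G$ be the set of $u\in\cV$ with the following property: for every $x\in\Sigma$ and all linearly independent $v,w\in T_xM$, there is $j\le3n-1$ such that
\[(\overline\nabla^j\Rm)(v,\ldots,v;w,v,v,w)\ne0.\]

\begin{teo}\label{thm:generic}
The set $\mathcal G$ is open and dense in $\cV$. The development of every $u\in\mathcal G$ satisfies the generic condition.
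\end{teo}
\begin{proof}
Fix an auxiliary positive definite metric on $E$, and let $P$ be the bundle of orthonormal pairs $\theta=(x,v,w)$ in $E$. It is a compact manifold of dimension $3n-1$. Consider the test
\[F_j(u,\theta)=T_j(u)(v,\ldots,v;w,v,v,w),\qquad j=0,\ldots,3n-1.\]
This expression is homogeneous in $v$ and in $w$, and it is unchanged when a multiple of $v$ is added to $w$. Hence $\mathcal G$ is the set of $u\in\cV$ for which $F(u,\cdot)$ has no zero on $P$.

We check \eqref{eq:transv}. Suppose that a nontrivial combination $\sum_jc_jD_uF_j(u,\theta)$ vanishes on $\Ker L$, and let $j$ be the largest index with $c_j\ne0$. Apply the combination to the waves $h_\lambda$ of a profile given by Lemma~\ref{lem:choice}, with $\xi=v$. By Lemma~\ref{lem:curv}, the result has modulus
\[\tfrac12\big|c_j\,k(v)^j\sigma(y,y)\big|\,\lambda^{j+1}+O(\lambda^{j+1/2}).\]
This is nonzero for large $\lambda$, a contradiction. So \eqref{eq:transv} holds. By Proposition~\ref{prop:sard} and Theorem~\ref{thm:nokids}, $\mathcal G$ is open and dense.

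Let $u\in\mathcal G$, and let $\beta$ be an inextendible causal geodesic in its development. It meets $\Sigma$, say at $\beta(0)$. Choose a parallel unit spacelike field $w\perp\beta'$ along $\beta$. The $j$-th derivative at $0$ of the function $\Rm(w,\beta',\beta',w)$ is $(\overline\nabla^j\Rm)(\beta',\ldots,\beta';w,\beta',\beta',w)$, which is nonzero for some $j$. So \eqref{eq:nongeneric} fails.
\end{proof}

\subsection{Local symmetries}
For $n=3$, the next statement can also be deduced from Theorem~\ref{thm:nokids} and \cite{BCS}.

\begin{prop}\label{prop:local}
For generic $u\in\cV$, no connected open subset of the development that meets $\Sigma$ carries a nontrivial Killing field.
\end{prop}
\begin{proof}
Let $P$ be the manifold of tuples $\theta=(x,v,w,\xi,A)$, where $v,w\in E_x$ are linearly independent, $\xi\in E_x\setminus\{0\}$ and $A\in\operatorname{End}(E_x)$. For $j=0,\ldots,\dim P$, put
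\[F_j(u,\theta)=\big(T_{j+1}(u)(\xi,\cdot)+A\cdot T_j(u)\big)(v,\ldots,v;w,v,v,w),\]
where $A\cdot T$ is the sum of the tensors obtained by inserting $A$ in one argument of $T$. For a profile given by Lemma~\ref{lem:choice}, Lemma~\ref{lem:curv} shows that $D_uF_j(u,\theta)h_\lambda$ has modulus
\[\tfrac12\big|k(\xi)k(v)^j\sigma(y,y)\big|\,\lambda^{j+2}+O(\lambda^{j+3/2}).\]
As before, this implies \eqref{eq:transv}. Exhaust $P$ by compact sets. By Proposition~\ref{prop:sard} and Theorem~\ref{thm:nokids}, $F(u,\cdot)$ has no zero for generic $u$.

On the other hand, a nontrivial Killing field $\xi$ as in the statement is nonzero at some $x\in\Sigma$, by (K). The identities $\mathcal L_\xi\overline\nabla^j\Rm=0$ then give a zero of $F(u,\cdot)$, with $A=\overline\nabla\xi(x)$.
\end{proof}

\subsection{Timelike incompleteness}
The next proposition strengthens the conclusion of the Hawking--Penrose theorem when there is a compact Cauchy hypersurface. Its ingredients are classical: rays from a compact hypersurface, as in \cite{EG}, and the Riccati equation along geodesics without conjugate points \cite[Chapter~12]{BEE}. The point is to use the Riccati equation before passing to the limit, since the limit geodesic may be null and incomplete.

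\begin{prop}\label{prop:timelike}
Let $(M,\bar g)$ be a spacetime with a compact spacelike Cauchy hypersurface $\Sigma$, such that $\Ric(v,v)\ge0$ for all timelike $v$. If $M$ satisfies the generic condition, then it is timelike geodesically incomplete.
\end{prop}
\begin{proof}
Assume that $M$ is timelike geodesically complete, and let $d$ be the Lorentzian distance. The function $d(\Sigma,\cdot)$ is finite and continuous, and on $I^+(\Sigma)$ it is realized by geodesics normal to $\Sigma$. By completeness it is unbounded. Since $\Sigma$ is compact, a limit of realizing geodesics gives a unit speed geodesic $c:\R\to M$ with $c(0)\in\Sigma$ and $d(\Sigma,c(T))=T$ for all $T\ge0$.

For a positive integer $r$, put $p=c(-r)$ and $T=d(p,\Sigma)$. A maximal geodesic from $p$ to $c(T)$ has length at least $r+T$, and it crosses $\Sigma$ once. Its part to the past of $\Sigma$ has length at most $d(p,\Sigma)=T$. Its part to the future of $\Sigma$ has length at most $d(\Sigma,c(T))=T$. Therefore each part has length at least $r$.

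Parameterize this geodesic affinely as $\beta_r$, with $\beta_r(0)\in\Sigma$ and $\bar g(\beta_r'(0),\nu)=-1$. Its speed is then at most $1$, so $\beta_r$ is defined and maximal on $[-r,r]$. Along a subsequence, $\beta'_r(0)$ converges to a nonzero causal vector. Let $\beta$ be the inextendible geodesic with this initial vector. We show that $\beta$ satisfies \eqref{eq:nongeneric}, contrary to the generic condition.

By maximality, no point of $\beta_r\vert_{(-r,r)}$ is conjugate to $\beta_r(-r)$. The Jacobi fields orthogonal to $\beta_r'$ and vanishing at $-r$ therefore define, on $(-r,r)$, a symmetric endomorphism $U_r$ of the positive definite bundle $(\beta_r')^\perp$, which satisfies
\begin{equation}\label{eq:riccati}
U_r'+U_r^2+R(\cdot,\beta_r')\beta_r'=0.
\end{equation}
Its trace $\vartheta_r$ satisfies $\vartheta_r'\le-|U_r|^2\le-\vartheta_r^2/n$. Since $\vartheta_r$ is finite on $(-r,r)$, it follows that $|\vartheta_r(s)|\le n/(r-|s|)$. Hence, for every fixed $\delta>0$,
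\begin{equation}\label{eq:small}
\int_{-\delta}^\delta|U_r|^2\,\dd s\le\vartheta_r(-\delta)-\vartheta_r(\delta)\le\frac{2n}{r-\delta}\longrightarrow0.
\end{equation}

Let $w\perp\beta'$ be parallel along $\beta$. The hyperplanes $\beta_r'(0)^\perp$ converge to $\beta'(0)^\perp$, so we can choose parallel fields $w_r\perp\beta_r'$ along $\beta_r$ with $w_r(0)\to w(0)$. The constants $\bar g(w_r,w_r)$ are bounded. Let $\chi$ be a smooth function with compact support in the domain of $\beta$. By \eqref{eq:riccati},
\[\int\chi\,\Rm(w_r,\beta_r',\beta_r',w_r)\,\dd s=\int\chi'\,\bar g(U_rw_r,w_r)\,\dd s-\int\chi\,\bar g(U_rw_r,U_rw_r)\,\dd s.\]
The right side tends to $0$ by \eqref{eq:small}. By continuous dependence on initial conditions, the left side tends to $\int\chi\,\Rm(w,\beta',\beta',w)\,\dd s$. Since $\chi$ is arbitrary, \eqref{eq:nongeneric} holds.
\end{proof}

\begin{cor}\label{cor:incomplete}
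Let $\Sigma$ be a closed connected manifold of dimension $n\ge3$, and let $\Lambda=0$. The development of every element of the open and dense set $\mathcal G\subset\cV$ is timelike geodesically incomplete.
\end{cor}
\begin{proof}
The development is Ricci flat. Apply Theorem~\ref{thm:generic} and Proposition~\ref{prop:timelike}.
\end{proof}

\section{Final remarks and open problems}\label{sec:final}

The proof of Corollary~\ref{cor:incomplete} also works for $\Lambda<0$, where incompleteness is classical. For $\Lambda>0$, Theorems~\ref{thm:nokids} and~\ref{thm:generic} remain valid, but the energy condition fails, and incompleteness is not generic because de Sitter space is stable \cite{Fri}. The restriction $n\ge3$ is necessary: for $n=2$ and $\Lambda=0$, every vacuum spacetime is flat.

Theorem~\ref{thm:nokids} has a consequence for cosmic censorship. Petersen and R\'acz \cite{PR} proved that a smooth Ricci flat spacetime with a compact Cauchy horizon, whose surface gravity can be normalized to a nonzero constant, has a nontrivial Killing field on the globally hyperbolic side. So, on every closed manifold, the data with $\Lambda=0$ whose development can be extended through such a horizon are nowhere dense, with no condition on the mean curvature. Our argument says nothing about degenerate horizons.

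Bartnik's conjecture itself is not settled here. A vacuum counterexample would have its data in the closed nowhere dense set $\cV\setminus\mathcal G$. By the proof of Proposition~\ref{prop:timelike}, it would contain a causal geodesic satisfying \eqref{eq:nongeneric}. It would be interesting to know whether the estimate \eqref{eq:small}, which does not require null completeness, gives further rigidity along this geodesic.

Finally, the computations of Section~\ref{sec:waves} are local, and they use the compactness of $\Sigma$ only through Lemma~\ref{lem:inverse}. It is natural to ask for analogues of Theorem~\ref{thm:generic} for asymptotically flat data, and for the Einstein equations coupled to matter.

\end{document}
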